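\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\overline{K}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{An optimal Beck theorem in arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C10, 11B75, 51E20}

\begin{document}

\begin{abstract}
Let $P$ be a set of $m$ points in the plane over a field $K$, at most half of them collinear. We find the least possible number of lines determined by $P$, up to absolute constants, for every $K$ and $m$. The only way to do substantially better than a generic set is matched by subsets of vector spaces over finite subfields of $K$. In particular, if $Q=2^f$ with $f$ prime and $A\subset\F_Q$, $|A|\ge2$, then $A\times A$ determines at least $c\min(|A|^4,Q^2)$ lines.

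We also show that $n$ points and $n$ lines over such a field $\F_Q$ have $O(n^{7/5}+n^2/Q)$ incidences, and that over $\F_s(t)$ or $\F_s((t))$ they have $O(s^{1/3}n^{4/3})$ incidences. The last bound is sharp.
\end{abstract}
\maketitle

\section{Introduction}

For a finite set $P$ of points in a plane, let $L(P)$ be the set of lines containing at least two of them. A theorem of Beck \cite{Be} from 1983 says that in the real plane $|L(P)|\ge c|P|^2$, provided that no line carries more than half of $P$. It can also be deduced from the incidence bound of Szemer\'edi and Trotter \cite{ST}. (The letters $c$ and $C$ stand for positive absolute constants, not always the same ones.) Helfgott and Rudnev \cite{HR} gave an explicit counterpart over prime fields: $|L(P)|\ge c|P|^{1+1/267}$ for $P=A\times A$, where $A\subset\F_p$ and $|A|<\sqrt p$.

We obtain the optimal statement of this kind, for all fields and for point sets of any shape and size. Let us first describe the obstruction. Suppose that $K$ has a finite subfield $\F_s$, and that $W\subset K^2$ is an $\F_s$-subspace of dimension $j+1$. A line through two points of $W$ contains at least $s$ of them, so
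\begin{equation}\label{subspace}
|L(W)|\le \frac{|W|^2}{s(s-1)}\le 2s^{2j}.
\end{equation}
Accordingly, for $x>0$ we put
\[
B_K(x)=\min\Big(\{x^2\}\cup\{s^{2j}:\ \F_s\subseteq K,\ j\ge1,\ s^{j+1}\ge x\}\Big),
\]
where $\F_s$ runs over the finite subfields of $K$ and $j$ over the integers.

\begin{theorem}\label{beck}
Let $K$ be any field. If $P\subset\PP^2(K)$ has $m\ge4$ points, and no line contains more than $m/2$ of them, then
\[
|L(P)|\ge c\,B_K(cm).
\]
Conversely, whenever $9\le m\le|K|^2$, there is such a set with $|L(P)|\le 2B_K(m)$.
\end{theorem}

All constants are independent of $K$ and of its characteristic. For example, let $s_0$ be the order of the largest proper subfield of $\F_Q$, with $s_0=1$ if $Q$ is prime. Then every $A\subset\F_Q$ with $|A|\ge2$ satisfies
\begin{equation}\label{product}
|L(A\times A)|\ge c\min\big(|A|^4/s_0^2,\ Q^2\big).
\end{equation}
Thus in $\F_{2^f}$, $f$ prime, a product $P=A\times A$ with $|A|<\sqrt{2^f}$ determines at least $c|P|^2$ lines, as it would in the real plane.

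Let $I(P,L)$ denote the number of incidences between a set $P$ of $m$ points and a set $L$ of $n$ lines. The first non-trivial bounds on $I(P,L)$ over $\F_p$ are due to Bourgain, Katz and Tao \cite{BKT}. The exponents of \cite{HR} were improved several times, notably in \cite{AMRS} and \cite{SZ}. In September 2026, Lewko \cite{Le} and, independently, Miao and Xie \cite{MX} proved that in characteristic $p$
\begin{equation}\label{lewko}
I(P,L)\le C\big((mn)^{2/3}+m+n+mn/p\big).
\end{equation}
By the usual deduction this gives $|L(P)|\ge c\min(m^2,p^2)$. So Theorem \ref{beck} is already known for prime fields, as it is in characteristic zero. What is new here is the case of all other fields, once $m$ is large compared with $p$.

In that range much less was available. Yu \cite{Yu} refined \eqref{lewko} to a bound that is tight over algebraically closed fields. His bound depends on the field only through $p$, and it gains at most a factor $p^{1/2}$ over the Cauchy--Schwarz bound. In characteristic $2$ it therefore gives nothing beyond $|L(P)|\ge cm$. Vinh's estimate \cite{Vi} deals with sets of more than $CQ$ points in $\F_Q^2$. For smaller sets that avoid subfields, Jones \cite{Jo} and Mohammadi \cite{Mo} obtained small power savings by sum-product methods.

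Theorem \ref{beck} rests on a description of rich lines, which also yields an incidence theorem. An \emph{$\F_s$-subline} of a line $\ell\subset\PP^2(K)$ is the image of $\PP^1(\F_s)$ under a projective isomorphism $\PP^1(K)\to\ell$. It has $s+1$ points.

\begin{theorem}\label{rich}
Let $K$ be any field, and let $P\subset\PP^2(K)$ have $m$ points.
\begin{enumerate}
\item[(i)] Let $l\ge2$ be an integer. With at most $C(m^2l^{-5/2}+m/l)$ exceptions, every line containing at least $l$ points of $P$ has at least $l/2$ points of $P$ on an $\F_s$-subline, for some finite subfield $\F_s\subseteq K$ with $s\le Cm/l$.
\item[(ii)] If a set $L$ of $n$ lines has $I=I(P,L)>C(m^{4/5}n^{3/5}+m+n)$, then $K$ has a finite subfield of order $s$ with $cI/n\le s\le Cmn/I$.
\end{enumerate}
\end{theorem}

Over $\F_Q$, with $s_0$ as above, part (ii) gives
\begin{equation}\label{fq}
I(P,L)\le C\big(m^{4/5}n^{3/5}+m+s_0n+mn/Q\big).
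\end{equation}
The exponent $5/2$ in part (i) is best possible; see the end of Section \ref{secrich}.

For function fields a different argument gives the full Szemer\'edi--Trotter theorem.

\begin{theorem}\label{ff}
Let $K$ have characteristic $p>0$, and suppose that the elements of $K$ algebraic over $\F_p$ form a finite field $\F_s$. Then any $m$ points and $n$ lines in $\PP^2(K)$ satisfy
\[
I(P,L)\le 4s^{1/3}(mn)^{2/3}+2m+2n.
\]
\end{theorem}

This applies to $\F_s(t)$, to $\F_s((t))$, and to every finitely generated field of positive characteristic. Both the exponent $2/3$ and the factor $s^{1/3}$ are sharp. The previous bound for these fields, with a constant depending on the field, was $O(m^{8/9}n^{5/9}+m+n)$. It is due to Tartarotti \cite{Ta}, who built on work of Bays and Martin \cite{BM}. By Elekes's argument \cite{El}, Theorem \ref{ff} gives $\max(|A+A|,|A\cdot A|)\ge cs^{-1/4}|A|^{5/4}$ for finite $A\subset K$. Bloom and Jones \cite{BJ} had the exponent $6/5-\varepsilon$ in $\F_s((t))$.

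\begin{remark}
Unlike Theorems \ref{beck} and \ref{ff}, the bound \eqref{fq} is probably not optimal. We expect that $I>C((mn)^{2/3}+m+n)$ forces $K$ to have a subfield of order between $cI^3/(mn)^2$ and $Cmn/I$. This would replace $n^{7/5}$ by $n^{4/3}$ over $\F_{2^f}$, $f$ prime. We have not been able to prove it.
\end{remark}

\subsection{Sources of the method}
The lifting of lines to three dimensions, and the contents of Lemmas \ref{interp}--\ref{bezout}, come from \cite{Le} and \cite{MX}, up to changes of formulation. So does the interpolation at the start of the proof of Theorem \ref{ff}. Hasse derivatives were brought into this setting by Yu \cite{Yu}. The polynomials $H_j$ in Section \ref{secbeck} are relatives of the flecnode polynomial, introduced to incidence geometry by Guth and Katz \cite{GK}. Extracting sublines from a lacunary polynomial has precedents in the theory of blocking sets \cite{Sz}, and partial Frobenius maps, which we use in Section \ref{secff}, are familiar from Drinfeld's work. The main new step is to determine the structure of the surfaces on which the argument for \eqref{lewko} breaks down.

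\section{Background in the polynomial method}\label{secback}

From now on $X\ll Y$ and $Y\gg X$ mean $X\le CY$. Let $\K$ be an algebraic closure of $K$. Given a finite set $P\subset\PP^2(K)$, we choose projective coordinates over $\K$ so that the points of $P$ are affine, $u=(x_u,y_u)$, and the lines of $L(P)$ have equations $y=ax+b$ with pairwise distinct slopes $a$. This is possible because $\K$ is infinite. The cross-ratio of four collinear points of $P$ lies in $K$, and equals the cross-ratio of their abscissae.

For non-zero $F\in\K[x,y,z]$, let $d(F)$ be its total degree in $x,y$, and $r(F)$ its degree in $z$. Both are additive on products. We say that $F$ \emph{contains} the line $y=ax+b$ if $F(x,ax+b,a)$ is the zero polynomial. If a product contains a line, then so does one of its factors. For a point $u$, let $\nu_u(F)\le\infty$ be the order of vanishing at $t=0$ of
\[
F(x_u+t,\,y_u+zt,\,z)\in\K(z)[t].
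\]

\begin{lemma}\label{interp}
If $d,r\ge0$ are integers with $(d+2)(r+1)>2n$, then any $n$ non-vertical lines are contained in a non-zero $F$ with $d(F)\le d$ and $r(F)\le r$.
\end{lemma}
\begin{proof}
There are $\binom{d+2}{2}(r+1)$ unknown coefficients and $n(d+1)$ homogeneous linear conditions.
\end{proof}

\begin{lemma}\label{contact}
If $F$ contains $j$ lines through $u$, then $\nu_u(F)\ge j-r(F)$.
\end{lemma}
\begin{proof}
The coefficient of $t^i$ in $F(x_u+t,y_u+zt,z)$ has degree at most $r(F)+i$ in $z$, and it vanishes at the $j$ slopes.
\end{proof}

\begin{lemma}\label{bezout}
Let $F$ be irreducible with $d(F)\ge1$, and suppose that $F\nmid F'$. Then
\begin{equation}\label{bez}
\sum_{u\in P}\min\big(\nu_u(F),\nu_u(F')\big)\le d(F)\,d(F'),
\end{equation}
and at most $d(F)r(F')+d(F')r(F)$ lines of $L(P)$ are contained in both $F$ and $F'$.
\end{lemma}
\begin{proof}
By Gauss's lemma, $F$ and $F'$ are coprime in $\K(z)[x,y]$. If $\nu$ is the minimum in \eqref{bez}, both lie in the ideal $(y-y_u-z(x-x_u),\,(x-x_u)^\nu)$, which has colength $\nu$. So \eqref{bez} follows from B\'ezout's theorem.

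For the second claim, suppose that $F$ contains a line of slope $a$. Then $F$ involves $y$, since otherwise $z-a$ would divide it. The resultant of $F$ and $F'$ with respect to $y$ is a non-zero element of $\K[x,z]$ lying in the ideal $(F,F')$. Its degree in $z$ is at most $d(F)r(F')+d(F')r(F)$. It is divisible by $z-a$ for the slope $a$ of each common line, and these slopes are distinct.
\end{proof}

Put $w=y-zx$, so that $\K[x,y,z]=\K[x,z,w]$. Suppose that $F\notin\K[z,w]$. In characteristic $p>0$, let $q(F)$ be the largest $q\in\{1,p,p^2,\dots\}$ with $F\in\K[x^q,z,w]$. In characteristic zero put $q(F)=1$. In either case $q(F)\le d(F)$.

Given a power $q$ of $p$ and a polynomial $H(X,Y,z,w)$ in four independent variables, write
\[
H^*=H(x^q,\,y^q,\,z,\,y-zx)\in\K[x,y,z].
\]
Note that $H^*$ contains the line $y=ax+b$ if and only if $H(X,a^qX+b^q,a,b)=0$ identically.

\begin{lemma}\label{star}
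The map $G\mapsto G^*$ is a bijection from the polynomials of degree less than $q$ in $w$ onto $\K[x^q,z,w]$. Each monomial $X^iY^{i'}z^hw^j$ of such a $G$ satisfies
\[
q(i+i')+j\le d(G^*),\qquad h+j\le r(G^*).
\]
\end{lemma}
\begin{proof}
The identity $w^q=y^q-z^qx^q$ shows that the image is $\K[x^q,z,w]$. Write $G=\sum_{j<q}g_j(X,Y,z)w^j$. The terms of $G^*$ in which the exponents of $x$ and $y$ are congruent to $j$ and $0$ modulo $q$ add up to $(-zx)^jg_j(x^q,y^q,z)$. This gives injectivity and both inequalities.
\end{proof}

\section{Proof of Theorem \ref{beck}}\label{secbeck}

Let $P$ be a set of $m$ points, with coordinates fixed as in Section \ref{secback}. Most of the work goes into the following statement.

\begin{proposition}\label{main}
There is an absolute constant $C_0$ with the following property. Let $P'\subseteq P$, let $l\ge2$ be an integer, and let $L$ be a set of $n$ lines, each containing at least $l$ points of $P'$. Suppose that
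\begin{equation}\label{hyp}
n\ge C_0\big(m^2l^{-5/2}+m/l\big),
\end{equation}
and put $k=nl/m$. Then $K$ has positive characteristic, and there are an irreducible $F\notin\K[z,w]$ and a set $V\subseteq P'$ such that, with $q=q(F)$,
\begin{enumerate}
\item[(a)] $k\ll q\le d(F)\ll m/l$;
\item[(b)] $|V|\gg kl$, and $\nu_u(F)\ge q$ for all $u\in V$;
\item[(c)] some line of $L$ has at least $l/2$ points of $P'$ on a subline over the field $K\cap\F_q$.
\end{enumerate}
\end{proposition}

\begin{proof}
The implied constants will not depend on $C_0$, which we take to be large. Put $M=kl^2/m$. By \eqref{hyp},
\[
k\ge C_0,\qquad M\ge C_0\sqrt l .
\]
Counting pairs of points gives $n\le 2m^2/l^2$, that is, $M\le2l$. So $l$ is large as well.

\smallskip
\emph{Step 1: passing to one irreducible surface.}
Keep exactly $l$ incidences with $P'$ on each line of $L$, so $mk$ in all. Let $d_0=\lceil200m/l\rceil$. By Lemma \ref{interp}, all lines of $L$ are contained in a non-zero $F_0$ with $d(F_0)\le d_0$ and $r(F_0)\le k/100$. Write $F_0$ as a product of irreducible factors $F_i$, and assign each line to one factor containing it. Put
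\[
\kappa_i=10\,r(F_i)+\frac{k\,d(F_i)}{10d_0},\qquad\text{so that}\qquad\sum_i\kappa_i\le k/5 .
\]
Apply the following rules for as long as one of them deletes something.
\begin{enumerate}
\item If a point has fewer than $\kappa_i$ remaining incidences with lines assigned to $F_i$, delete these.
\item If the lines assigned to $F_i$ have fewer than $mk\,d(F_i)/(10d_0)$ remaining incidences in total, delete these.
\item If a line has fewer than $3l/4$ remaining incidences, delete these.
\end{enumerate}
Rule (1) deletes at most $mk/5$ incidences, and rule (2) at most $mk/10$. A line affected by rule (3) has already lost more than $l/4$ incidences to rule (1), so rule (3) deletes at most $3mk/5$. Hence some factor $F=F_i$ retains incidences.

Let $I$ be their number, and let $V$ and $L'$ be the points and lines involved in them. Write $d=d(F)$, $r=r(F)$ and $\kappa=\kappa_i$. Each line of $L'$ has between $3l/4$ and $l$ of these incidences. Each $u\in V$ has $k_u\ge\kappa$ of them. Since $d\le d_0\ll m/l$, we have
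\begin{equation}\label{sizes}
I\gg kld\gg Md^2,\qquad \kappa\ge10r,\qquad \kappa\gg Md/l .
\end{equation}

By Lemma \ref{contact}, $\nu_u(F)\ge k_u-r>0$ for $u\in V$. Suppose that $\nu_u(F)=\infty$. Then $F$ is a constant multiple of $y-y_u-z(x-x_u)$. So $r=1$ and all lines of $L'$ pass through $u$. Any other point of $V$ then lies on just one line of $L'$, contrary to $\kappa\ge10$. Hence
\begin{equation}\label{nu}
0<k_u-r\le\nu_u(F)\le d\qquad(u\in V).
\end{equation}
In particular $F(x_u+t,y_u+zt,z)$ depends on $t$, and so $F\notin\K[z,w]$.

\smallskip
\emph{Step 2: the surface is unique, and $r$ is small.}
We claim that
\begin{equation}\label{unique}
\begin{gathered}
\text{if $F'$ contains all lines of $L'$, \ $r(F')\le\kappa/2$ \ and \ $2d\cdot d(F')<I$,}\\
\text{then $F\mid F'$.}
\end{gathered}
\end{equation}
Indeed, by Lemma \ref{contact} both $\nu_u(F)$ and $\nu_u(F')$ are at least $k_u/2$ on $V$. So the left-hand side of \eqref{bez} is at least $I/2$, and \eqref{bez} fails.

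Let $d'$ be the largest integer with $2dd'<I$, and let $r'=\lfloor6d/l\rfloor$. Then $(d'+2)(r'+1)>3I/l>2|L'|$, and $r'\le\kappa/2$ by \eqref{sizes}. Lemma \ref{interp} and \eqref{unique} give a non-zero multiple of $F$ of degree at most $r'$ in $z$. Therefore
\begin{equation}\label{rsmall}
r\le 6d/l\ll\kappa/M .
\end{equation}
By \eqref{nu} we now have $k_u\le2d$, whence $|V|\ge I/(2d)\gg kl$.

\smallskip
\emph{Step 3: a large power of the characteristic.}
Let $q=q(F)$, and write $F=\Phi(x^q,z,w)$. The derivative $\Phi'$ of $\Phi$ in its first variable is non-zero. We have
\begin{equation}\label{shift}
F(x+t,y+zt,z)=\Phi(x^q+t^q,z,w).
\end{equation}
Let $\dot F=\Phi'(x^q,z,w)$ be the coefficient of $t^q$ in \eqref{shift}. It contains every line that $F$ contains, and $d(\dot F)\le d$, $r(\dot F)\le r+q$. Comparing degrees in $x$ in the ring $\K[x,z,w]$, we see that $F\nmid\dot F$.

Since $2d^2<I$, it follows from \eqref{unique} that $r+q>\kappa/2$, and so $q>4r$. By Lemma \ref{bezout} and \eqref{sizes},
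\[
kd\ll I/l\le|L'|\le d(2r+q)\le2dq .
\]
Thus $q\gg k$. In particular $q>1$, so the characteristic $p$ is positive. By \eqref{shift}, $\nu_u(F)$ is a multiple of $q$, and it is positive on $V$. This proves (a) and (b).

\smallskip
\emph{Step 4: a polynomial of low degree, and a good line.}
Write $F=G^*$ as in Lemma \ref{star}. Then $G$ is irreducible, because by that lemma a non-trivial factorisation of $G$ would give one of $F$. Its degree in $z,w$ is at most $r$. Its degree $e$ in $X,Y$ satisfies
\[
1\le e\le d/q\ll m/(kl)=l/M .
\]
As $M^2\ge C_0^2\,l$, the bounds \eqref{sizes} and \eqref{rsmall} give
\begin{equation}\label{room}
e\le l/4,\qquad (e+1)r\le\kappa/2,\qquad 4(e+1)d^2<I .
\end{equation}
Call $H(X,Y,z,w)$ \emph{small} if its degree is at most $(e+1)e$ in $X,Y$ and at most $(e+1)r$ in $z,w$. In that case $r(H^*)\le(e+1)r$ and $d(H^*)\le(e+1)(qe+r)\le2(e+1)d$. So, by \eqref{unique} and \eqref{room},
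\begin{equation}\label{small}
\text{if $H$ is small and $H^*$ contains all lines of $L'$, then $F\mid H^*$.}
\end{equation}
On the other hand, let $H$ be one of the partial derivatives $G_X,G_Y,G_z,G_w$, and suppose that $H\ne0$. By Lemma \ref{star}, $H^*\neq0$, and either $d(H^*)<d$ or $r(H^*)<r$. Hence $F\nmid H^*$.

For $u\in V$, the inequality $\nu_u(F)>0$ says that $G(x_u^q,y_u^q,z,y_u-zx_u)=0$ identically in $z$. Differentiating, we get
\begin{equation}\label{pencil}
G_z=x_u\,G_w\qquad\text{at }(x_u^q,y_u^q,a,b),
\end{equation}
for every line $y=ax+b$ through $u$.

We check that $G_Y\ne0$ and $G_w\ne0$. We have $\dot F=(G_X+z^qG_Y)^*$. If $G_Y=0$, then \eqref{small} applied to $G_X$ gives $F\mid\dot F$, which is false. Next suppose that $G_w=0$. By \eqref{pencil}, for each line of $L'$ the polynomial $G_z(X,a^qX+b^q,a,b)$ has at least $3l/4>e$ roots. So $G_z^*$ contains all lines of $L'$, and \eqref{small} forces $G_z=0$. But then $F\in\K[x^p,y^p,z^p]$ is a $p$-th power, contrary to its irreducibility.

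Consequently $F\nmid(G_YG_w)^*$. By \eqref{small}, there is a line $\ell_0\in L'$ which is contained neither in $G_Y^*$ nor in $G_w^*$.

\smallskip
\emph{Step 5: $G$ splits into linear factors.}
Define $H_0,\dots,H_e$ by
\[
G(X+tG_Y,\;Y-tG_X,\;z,\;w)=\sum_{j=0}^eH_j(X,Y,z,w)\,t^j .
\]
These polynomials are small. Let $y=ax+b$ be a line of $L'$. The polynomial $G(X,Y,a,b)$ vanishes on the line $Y=a^qX+b^q$. So at each point of that line the vector $(G_Y,-G_X)$ is a multiple of $(1,a^q)$, and all the $H_j$ vanish there. By \eqref{small}, $F\mid H_j^*$ for all $j$.

Let $\Omega$ be an algebraic closure of the fraction field of $\K[x,y,z]/(F)$. As $F\notin\K[z,w]$, the elements $z,w$ remain algebraically independent in $\Omega$, and $\Omega$ is an algebraic closure of $\K(z,w)$. In $\Omega[t]$ we have
\[
G(x^q+tG_Y^*,\;y^q-tG_X^*,\;z,\;w)=0,\qquad G_Y^*\ne0 .
\]
So $G$, regarded as an element of $\Omega[X,Y]$, has a linear factor. By Gauss's lemma $G$ is irreducible in $\K(z,w)[X,Y]$, so its irreducible factors over $\Omega$ are conjugate. Hence they are all linear.

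\smallskip
\emph{Step 6: the subline.}
Let $\ell_0$ be the line $y=ax+b$. Choose $X_0\in\K$ with $G_Y(X_0,a^qX_0+b^q,a,b)\ne0$, and put $\mathcal O=\K[[z-a,w-b]]$. By the formal implicit function theorem, there is a unique $\eta\in\mathcal O[[X-X_0]]$ with constant term $a^qX_0+b^q$ and $G(X,\eta,z,w)=0$. By the same uniqueness in one variable, $\eta$ reduces to $a^qX+b^q$ at $(z,w)=(a,b)$.

Embed $\Omega$ in an algebraic closure $\Omega'$ of the fraction field of $\mathcal O$. The ring $\Omega'[[X-X_0]]$ is a domain, so by Step 5 the pair $(X,\eta)$ is a zero of a linear factor of $G$. Hence $\eta=\alpha X+\beta$, where $\alpha,\beta\in\mathcal O$.

Differentiate the identity $G(X,\alpha X+\beta,z,w)=0$ in $z$ and in $w$, and set $(z,w)=(a,b)$. We obtain $\alpha_1,\beta_1,\alpha_2,\beta_2\in\K$ such that, on the line $Y=a^qX+b^q$,
\[
G_z=-(\alpha_1X+\beta_1)\,G_Y,\qquad G_w=-(\alpha_2X+\beta_2)\,G_Y .
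\]
By the choice of $\ell_0$, we have $(\alpha_2,\beta_2)\ne(0,0)$, and $G_Y$ has at most $e$ zeros on this line. So, by \eqref{pencil} and \eqref{room}, at least $3l/4-e\ge l/2$ points $u\in V\cap\ell_0$ satisfy
\begin{equation}\label{mobius}
x_u(\alpha_2x_u^q+\beta_2)=\alpha_1x_u^q+\beta_1 .
\end{equation}
If $(\alpha_1,\beta_1)=\lambda(\alpha_2,\beta_2)$ for some $\lambda$, then \eqref{mobius} reads $(x_u-\lambda)(\alpha_2x_u^q+\beta_2)=0$ and has at most two solutions. Hence the two vectors are independent, and \eqref{mobius} says that a fixed M\"obius transformation takes $x_u^q$ to $x_u$.

It follows that the cross-ratio $\chi$ of any four of these points satisfies $\chi=\chi^q$. It also lies in $K$. So the projective isomorphism $\ell_0\to\PP^1(K)$ that takes three of the points to $0,1,\infty$ takes all of them into $\PP^1(K\cap\F_q)$. This proves (c).
\end{proof}

For $l=2,4,8,\dots$, let $n_l$ be the number of lines containing at least $l$ and fewer than $2l$ points of $P$, and put $\theta_l=n_ll^2/m^2$. Counting ordered pairs of distinct points gives
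\begin{equation}\label{mass}
\sum_l\theta_l\ge\frac{m(m-1)}{4m^2}\ge\frac18 .
\end{equation}
To avoid a logarithmic loss, we show that this sum cannot be spread thinly over many values of $l$.

\begin{lemma}\label{scales}
If $\theta>0$ is smaller than a suitable absolute constant, then the number of $l$ with $\theta_l\ge\theta$ is $O(\theta^{-1/2}\log(1/\theta))$.
\end{lemma}

\begin{proof}
Only $O(\log(1/\theta))$ powers of two $l\le m$ lie outside $[\theta^{-4},\theta^2m]$. So, if the lemma fails, we can find $J=\lceil8\theta^{-1/2}\rceil$ values of $l$ in this interval, all with $\theta_l\ge\theta$, and with ratios of consecutive values at least $\theta^{-2}$.

Fix one such $l$, and let $U\subset P$ have at most $\sqrt\theta\,m/4$ points. At most $8|U|^2/l^2\le\theta m^2/(2l^2)$ lines contain $l/2$ or more points of $U$. Hence at least $\theta m^2/(2l^2)$ lines contain $l/2$ or more points of $P\setminus U$. Proposition \ref{main} applies to them, with $l/2$ in place of $l$. It gives a set $V\subseteq P\setminus U$ and an irreducible $F$ with
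\begin{equation}\label{piece}
|V|\gg\theta m,\qquad \theta m/l\ll q(F)\le d(F)\ll m/l,\qquad \nu_u(F)\ge q(F)\ \ (u\in V).
\end{equation}
Start with $U=\emptyset$, and add such sets $V$ to $U$ until $|U|>\sqrt\theta\,m/4$. This takes $O(\theta^{-1/2})$ steps.

Doing so for each of the $J$ values of $l$, we obtain $O(\theta^{-1})$ sets $V$, whose sizes add up to at least $2m$. Sets belonging to the same $l$ are disjoint. Let $(V,F)$ and $(V',F')$ belong to $l$ and $l'$, with $l<l'$. By \eqref{piece}, $q(F')\ll\theta q(F)$, so $F$ and $F'$ are not proportional. Then \eqref{bez} gives
\[
|V\cap V'|\le\frac{d(F)d(F')}{\min(q(F),q(F'))}\ll\frac{m}{\theta l}\le\theta^3m .
\]
The union of all the sets therefore has at least $2m-O(\theta m)>m$ points, which is absurd.
\end{proof}

We can now prove the lower bound in Theorem \ref{beck}. Put $\Lambda=|L(P)|$. Summing Lemma \ref{scales} over dyadic values of $\theta$, we find an absolute constant $\theta_*>0$ such that the terms with $\theta_l<\theta_*$ contribute at most $1/100$ to \eqref{mass}. The terms with $l\le m/(10\sqrt\Lambda)$ also contribute at most $1/100$. So there is an $l$ with
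\begin{equation}\label{goodl}
\theta_l\ge\theta_*,\qquad l>\frac{m}{10\sqrt\Lambda}.
\end{equation}

Suppose first that $\theta_*<C_0(l^{-1/2}+l/m)$. Then $l\ll1$ or $l\gg m$. If $l\ll1$, then $\Lambda\gg m^2$ by \eqref{goodl}. If $l\gg m$, then some line contains exactly $h$ points of $P$, where $m\ll h\le m/2$. Take $h$ points of $P$ off this line. The $i$-th of them is joined to the $h$ collinear points by $h$ lines, of which at most $i-1$ pass through an earlier one. So $\Lambda\ge h^2/2\gg m^2$ again.

Otherwise Proposition \ref{main} applies to the $n_l$ lines, with $k\ge\theta_*m/l$. Let $s$ be the order of $K\cap\F_q$. Then $q=s^j$ for some $j\ge1$, and $s\gg l$ by (c). By (a) and \eqref{goodl},
\[
s^{j+1}=sq\gg m,\qquad s^{2j}=q^2\ll m^2/l^2\ll\Lambda .
\]
In all cases $\Lambda\ge cB_K(cm)$.

It remains to construct the examples. If $B_K(m)=m^2$, put $A=B=K$. Otherwise $B_K(m)=s^{2j}$, where $j\ge1$ is least with $s^{j+1}\ge m$. Since $m\le|K|^2$, the field $K$ has $\F_s$-subspaces $A$ and $B$ of dimensions $\lceil(j+1)/2\rceil$ and $\lfloor(j+1)/2\rfloor$.

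In both cases $|A|\ge|B|\ge m^{1/3}>2$ and $|A||B|\ge m$. Let $b=\min(|B|,\lceil\sqrt m\rceil)\geq 3$. Then $A\times B$ contains a $\lceil m/b\rceil\times b$ grid; let $P$ consist of $m$ of its points. No line contains more than $\max(b,\lceil m/b\rceil)\le m/2$ of them. Finally $|L(P)|\le2B_K(m)$, trivially in the first case and by \eqref{subspace} in the second. \qed

\section{Proof of Theorem \ref{rich}}\label{secrich}

For (i), let $L$ be the set of exceptional lines. If its size satisfied \eqref{hyp}, then Proposition \ref{main} would give a line of $L$ with at least $l/2$ points of $P$ on a subline over $K\cap\F_q$, where $q\ll m/l$. Such a line is not exceptional.

For (ii), put $l_0=\lceil I/(2n)\rceil$, which we may assume to be large. Lines with fewer than $l_0$ points account for at most $I/2$ incidences. Any $N$ lines have at most $m+\binom N2$ incidences with $P$. It follows that at most $\sqrt m$ lines contain more than $2\sqrt m$ points, and that these account for at most $2m$ incidences.

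Suppose that $K$ has no subfield of order between $l_0/4$ and $Cm/l_0$, with $C$ as in (i). Then for $l\ge l_0$ every line with at least $l$ points is exceptional. For $l_0\le l\le2\sqrt m$ there are therefore $O(m^2l^{-5/2})$ such lines. Summing over $l=l_0,2l_0,4l_0,\dots$, we get
\[
I\ll m^2l_0^{-3/2}+m\ll m^2(n/I)^{3/2}+m .
\]
Hence $I\ll m^{4/5}n^{3/5}+m$, which proves (ii). \qed

\medskip
The following polynomial version of the usual grid shows the sharpness claimed in the introduction. Let $A_i\subset\F_s(t)$ be the set of polynomials of degree less than $i$. For $i,j\ge1$ take $P=A_i\times A_{i+j-1}$, and let $L$ consist of the lines $y=ax+b$ with $a\in A_j$ and $b\in A_{i+j-1}$. Then $m=s^{2i+j-1}$, $n=s^{i+2j-1}$, and each line has $s^i$ points. So
\[
I(P,L)=s^{1/3}(mn)^{2/3},
\]
which matches Theorem \ref{ff}. For $i=j=2$ there are $s^5=m^2l^{-5/2}$ lines with $l=s^2$ points each. If $s\ge3$, all of them are exceptional in Theorem \ref{rich}(i), since a subline has at most $s+1<l/2$ points.

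\section{Proof of Theorem \ref{ff}}\label{secff}

Adjoining an indeterminate to $K$ does not change $\F_s$. So we may assume that $K$ is infinite, that all points are affine, and that no line is vertical. We may also assume that $I=I(P,L)>2\max(m,n)$. Put $k=\lceil I/(2m)\rceil$ and $l=\lceil I/(2n)\rceil$, so that $k,l\ge2$.

Repeatedly remove points lying on fewer than $k$ lines, and lines containing fewer than $l$ points. Fewer than $I$ incidences are lost, so a non-empty configuration remains. From now on we work with it. We shall show that
\begin{equation}\label{goal}
k\le(s+1)r,\qquad\text{where } r=\lfloor4m/l^2\rfloor .
\end{equation}
This gives $I^3\le32(s+1)(mn)^2$, and hence the theorem. Suppose that \eqref{goal} fails.

The field $\F_s$ is perfect and algebraically closed in $K$, so $K\otimes_{\F_s}K$ is a domain \cite[Ch.~VIII, \S4]{La}. Let $\Omega$ be its fraction field. For $a\in K$ write $a'=a\otimes1$ and $a''=1\otimes a$. The map $a\mapsto a^s$ is injective and $\F_s$-linear. It therefore induces a field embedding $\phi:\Omega\to\Omega$ with
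\[
\phi(a')=(a')^s,\qquad\phi(a'')=a''\qquad(a\in K).
\]

Let $q\in\{1,p,p^2,\dots\}$, and let $G\in\Omega[X,Y,z,w]$ be non-zero, of degree at most $r$ in $z,w$. Call $(G,q)$ \emph{admissible} if $G$ vanishes at
\begin{equation}\label{flag}
\big((x_u')^q,\ (y_u')^q,\ a'',\ b''\big)
\end{equation}
for every incidence between a point $u$ and a line $y=ax+b$.

There is an admissible pair $(G,1)$ with $G$ of degree less than $l$ in $X,Y$. Indeed, it suffices that $G(x_u',y_u',z,y_u''-zx_u'')=0$ identically in $z$ for each $u$. This imposes at most $m(r+1)$ linear conditions on $\binom{l+1}2\binom{r+2}2>m(r+1)$ coefficients. Among all admissible pairs $(G,q)$, choose one for which the degree $e$ of $G$ in $X,Y$ is least. Then $e<l$.

Suppose that $e=0$. For each point $u$, the polynomial $G(z,y_u''-zx_u'')$ has at least $k>r$ roots, so $w-y_u''+zx_u''$ divides $G$. Then there are at most $r$ points. But there are more than $k$ points, since $l\ge2$. Hence $e\ge1$.

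If $G_X=G_Y=0$, then $G=G_1(X^p,Y^p,z,w)$, and $(G_1,pq)$ is an admissible pair of smaller degree. So one of $G_X,G_Y$ is non-zero. By minimality, it fails to vanish at some point \eqref{flag}.

For each line $y=ax+b$ of the configuration, the polynomial $G(X,(a')^qX+(b')^q,a'',b'')$ has at least $l>e$ roots, so it is zero. Differentiating in $X$ gives
\begin{equation}\label{tangent}
G_X+(a')^qG_Y=0\qquad\text{at every point \eqref{flag}.}
\end{equation}
In particular $G_Y\ne0$ at some point \eqref{flag}. Let $u$ be the corresponding point of $P$. Let $g(z)$ and $h(z)$ be the values of $G_Y$ and $-G_X$ at $((x_u')^q,(y_u')^q,z,y_u''-zx_u'')$. These are polynomials of degree at most $r$, and $g\ne0$. By \eqref{tangent}, the slopes $a$ of the lines through $u$, of which there are at least $k$, satisfy
\begin{equation}\label{slope}
h(a'')=(a')^q\,g(a'').
\end{equation}

Let $g^\phi$ and $h^\phi$ be obtained by applying $\phi$ to the coefficients. Applying $\phi$ to \eqref{slope}, and separately raising \eqref{slope} to the power $s$, we get
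\[
h^\phi(a'')=(a')^{qs}g^\phi(a''),\qquad h(a'')^s=(a')^{qs}g(a'')^s .
\]
So $h^sg^\phi-g^sh^\phi$ has at least $k$ roots. Its degree is at most $(s+1)r<k$, so it is zero. Thus
\[
(h/g)^s=h^\phi/g^\phi .
\]
As rational functions of $z$, the left-hand side has degree $s\deg(h/g)$ and the right-hand side has degree $\deg(h/g)$. Hence $h/g$ is constant.

By \eqref{slope}, $(a')^q$ then takes the same value for at least $k-r$ distinct slopes $a$. Since $k\ge2$ and $k>(s+1)r$, we have $k-r\ge2$. This is impossible, because $a\mapsto(a')^q$ is injective. So \eqref{goal} holds. \qed

\begin{thebibliography}{99}

\bibitem{AMRS} E. Aksoy Yazici, B. Murphy, M. Rudnev and I. Shkredov, \emph{Growth estimates in positive characteristic via collisions}, Int. Math. Res. Not. (2017), no.~23, 7148--7189.

\bibitem{BM} M. Bays and J.-F. Martin, \emph{Incidence bounds in positive characteristic via valuations and distality}, Ann. H. Lebesgue \textbf{6} (2023).

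\bibitem{Be} J. Beck, \emph{On the lattice property of the plane and some problems of Dirac, Motzkin and Erd\H{o}s in combinatorial geometry}, Combinatorica \textbf{3} (1983), 281--297.

\bibitem{BJ} T. F. Bloom and T. G. F. Jones, \emph{A sum-product theorem in function fields}, Int. Math. Res. Not. (2014).

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004), 27--57.

\bibitem{El} G. Elekes, \emph{On the number of sums and products}, Acta Arith. \textbf{81} (1997), 365--367.

\bibitem{GK} L. Guth and N. H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. \textbf{225} (2010), 2828--2839.

\bibitem{HR} H. A. Helfgott and M. Rudnev, \emph{An explicit incidence theorem in $\F_p$}, Mathematika \textbf{57} (2011), 135--145.

\bibitem{Jo} T. G. F. Jones, \emph{Explicit incidence bounds over general finite fields}, Acta Arith. \textbf{150} (2011).

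\bibitem{La} S. Lang, \emph{Algebra}, revised third edition, Springer, 2002.

\bibitem{Le} M. Lewko, \emph{A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{MX} C. Miao and R. Xie, \emph{The Szemer\'edi--Trotter estimate in finite field with its applications}, arXiv:2609.35190.

\bibitem{Mo} A. Mohammadi, \emph{Szemer\'edi--Trotter type results in arbitrary finite fields}, Integers \textbf{20} (2020); arXiv:1808.05543.

\bibitem{SZ} S. Stevens and F. de Zeeuw, \emph{An improved point-line incidence bound over arbitrary fields}, Bull. Lond. Math. Soc. \textbf{49} (2017), 842--858.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica \textbf{3} (1983), 381--392.

\bibitem{Sz} P. Sziklai, \emph{On small blocking sets and their linearity}, J. Combin. Theory Ser. A \textbf{115} (2008), 1167--1182.

\bibitem{Ta} M. Tartarotti, \emph{Relative distality and incidence bounds in positive characteristic}, arXiv:2610.37532.

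\bibitem{Vi} L. A. Vinh, \emph{The Szemer\'edi--Trotter type theorem and the sum-product estimate in finite fields}, European J. Combin. \textbf{32} (2011), 1177--1181.

\bibitem{Yu} H.-H. H. Yu, \emph{Two proofs and a tight Szemer\'edi--Trotter theorem}, arXiv:2610.10649.

\end{thebibliography}

\end{document}
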